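\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\qed}{\hfill $\square$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\begin{document}

\title{Tight Lower Bounds for Path-Following Interior Point Methods
with General Barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether longer steps, curved steps or a different barrier can improve
the ${\cal O}(\sqrt n\log(1/\varepsilon))$ iteration bound of path-following
methods for linear programming. For methods which stay within a constant
factor of the central path the answer is negative. We prove a matching lower
bound for every self-concordant barrier for the nonnegative orthant, and for
the volumetric, Lee--Sidford, universal and entropic barriers of the feasible
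polytope. We also show that the bound ${\cal O}(\sqrt n\,{\cal L})$ in the
input length ${\cal L}$ is tight up to a factor $\log n$, and that
$\Omega(\sqrt m)$ steps can be necessary for a maximum flow problem with $m$
arcs of unit capacity.
\end{abstract}

{\it Keywords:} Interior Point Methods, Linear Programming, Self-Concordant
Barriers, Central Path, Lower Bounds, Maximum Flow.

\section{Introduction}

A path-following method reduces the optimality gap of a linear program with
$n$ nonnegative variables by a factor $\varepsilon$ in
${\cal O}(\sqrt n\log(1/\varepsilon))$ iterations \cite{Renegar}. With a
self-concordant barrier of parameter $\nu$ the bound is
${\cal O}(\sqrt\nu\log(1/\varepsilon))$ \cite{NN}. These estimates come from
steps of a fixed short length. Methods which adapt the step to the shape of
the path are usually far faster, and it is a long-standing question whether
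some combination of a barrier and a step rule also does better in the worst
case; see the discussions in \cite{MT,AGV,Vladu}.

For the logarithmic barrier there are several partial answers. Todd and Ye
\cite{TY} showed that a large class of long-step methods may need
$\Omega(n^{1/3})$ iterations to reduce the gap by a constant factor. Deza,
Nematollahi, Terlaky and Zinchenko \cite{DNT,DTZ} bent the central path of the
Klee--Minty cube by adding redundant constraints, and obtained lower bounds of
order $\sqrt n$ divided by a power of $\log n$. Mut and Terlaky \cite{MT}
proved that, for any fixed $\delta>0$, a variant of the predictor-corrector
method of \cite{MTY} may need $n^{1/2-\delta}$ iterations for a constant
reduction of the barrier parameter.

Much less is known for other barriers. The volumetric barrier \cite{Vaidya},
the Lewis weight barrier of Lee and Sidford \cite{LS}, the universal barrier
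\cite{NN} and the entropic barrier \cite{BE} all discount or ignore repeated
constraints. Nematollahi and Terlaky \cite{NT} sought a Klee--Minty
construction for the volumetric path and completed it in dimension two.
Allamigeon, Gaubert and Vandame \cite{AGV}, extending \cite{ABGJ}, proved that
no self-concordant barrier gives a strongly polynomial path-following method.
Their exponential lower bound arises because $\log(1/\varepsilon)$ is itself
exponential, so it leaves open whether the factor $\sqrt n$ is needed.

We show that it is needed. As in \cite{ABGJ,AGV,ADLNV}, we count the pieces of
a trajectory which stays close to the path, with no restriction on how the
pieces are computed. Suppose that closeness is measured up to a factor $\beta$
in each variable, and that $\log(1/\varepsilon)={\cal O}(\sqrt n)$. We prove
the lower bound
\[
  \Omega\Big(\sqrt{n/\beta}\,\log(1/\varepsilon)\Big)
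\]
in two settings. Theorem~\ref{ThmOrthant} covers every self-concordant barrier
for the orthant, whatever its parameter. Theorem~\ref{ThmBalanced} covers the
four barriers named above, on a polytope which has no redundant constraints.
For barriers with $\nu={\cal O}(n)$ the bound is attained, simultaneously in
$n$, $\beta$ and $\varepsilon$. Polynomial steps of degree $p$ save at most a
factor of order $p$. Theorem~\ref{ThmHigh} extends both results to much higher
accuracy at the cost of a logarithmic factor, and shows that the classical
bound in terms of the input length is nearly tight. Theorem~\ref{ThmFlow}
gives a lower bound for maximum flow with unit capacities, where the known
improvements on $\sqrt m$ iterations \cite{Madry,LiuS} reweight the barrier.

Three ingredients of the examples are borrowed. Polygons which approximate a
smooth curve were used for lower bounds by Powell \cite{Powell}. Pushing the
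path to the boundary with a repeated constraint is the device of \cite{DNT}.
The compact description of a polygon by reflections is due to Ben-Tal and
Nemirovski \cite{BN}; see also \cite{KP}. To pass to general barriers we regard
their central points as feasible, inexact solutions of the logarithmic
centrality conditions, with the whole error in the complementarity equation.
We bound this error pointwise for the four barriers of a polytope, and on
average over the symmetries of the orthant for an arbitrary barrier.

Section~\ref{Back} defines the class of trajectories and collects the facts
about barriers which we need. Section~\ref{Lower} contains the lower bounds.
Section~\ref{Scope} explains which algorithms they cover and which they do
not, and Section~\ref{Concl} concludes.

\section{Barriers and trajectories: background}
\label{Back}

We consider linear programs
\begin{equation}
  \min\ c^Tx\quad\mbox{s.t.}\quad Ax=b,\quad x\ge0,\qquad x\in\R^n,
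  \label{LP}
\end{equation}
which have a strictly positive feasible point and bounded level sets. We
normalize the optimal value to zero, so that $c^Tx$ is the optimality gap.
Inequalities between vectors are componentwise.

Let $F$ be a barrier for the feasible set, defined on its relative interior.
We write $x_F(g)$ for the minimizer of $F$ among the feasible points with
$c^Tx=g$. It satisfies $t\,c^T\Delta+\nabla F(x_F(g))^T\Delta=0$ for all
$\Delta\in\ker A$ and some multiplier $t=t(g)$. The points with $t>0$ form the
{\it central path}. More generally, a {\it path} is any family of strictly
feasible points $x(g)$ with $c^Tx(g)=g$.

A {\it trajectory of degree $p$ with $K$ arcs} is a continuous feasible curve
made of $K$ pieces, each parametrized by polynomials of degree at most $p$.
For $p=1$ it is a polygonal line. Let $\beta\ge1$. The trajectory
{\it $\beta$-follows} a path on an interval if, for each $g$ in that interval,
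it contains a point $x$ with
\begin{equation}
  x\le\beta\,x(g).
  \label{follow}
\end{equation}
Inequality (\ref{follow}) extends to every affine function $\phi$ which is
nonnegative on the feasible set:
\begin{equation}
  \phi(x)\le\beta\,\phi(x(g)).
  \label{affine}
\end{equation}
Indeed, the point $(\beta'x(g)-x)/(\beta'-1)$ is feasible for every
$\beta'>\beta$.

We use four standard properties of a self-concordant barrier with parameter
$\nu$ and local norm $\|\cdot\|_x$ \cite[Ch.~4]{Nesterov}:
\begin{itemize}
\item[(S1)] the unit ball of $\|\cdot\|_x$ around $x$ is feasible;
\item[(S2)] $F(x')\ge F(x)+\nabla F(x)^T(x'-x)+r-\ln(1+r)$, where
$r=\|x'-x\|_x$;
\item[(S3)] $g\le\nu/t(g)$ on the central path;
\item[(S4)] $\nabla F(x)^T\Delta<0$ for every nonzero recession direction
$\Delta$ of the domain.
\end{itemize}
The first lemma connects (\ref{follow}) with the usual proximity measures. The
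second gives the upper bound which we will match.

\begin{lem}
\label{Prox}
Let $F$ be self-concordant, let $x$ be strictly feasible and let $g=c^Tx$. If
$F(x)\le F(x_F(g))+\omega$, then $x\le(2\omega+2)\,x_F(g)$. The hypothesis
holds whenever, for some $t$, the value of $t\,c^Tx+F(x)$ is within $\omega$ of
its minimum.
\end{lem}

{\bf Proof:}
Let $\hat x=x_F(g)$ and $r=\|x-\hat x\|_{\hat x}$. As
$\nabla F(\hat x)^T(x-\hat x)=0$, property (S2) gives $r-\ln(1+r)\le\omega$,
and so $r\le2\omega+1$. By (S1), $|x_i-\hat x_i|\le r\hat x_i$ for all $i$. The
last assertion follows from $c^Tx=c^T\hat x$.
\qed

\begin{lem}
\label{Upper}
Let $F$ be a self-concordant barrier with parameter $\nu$, let
$3\le\beta\le\nu$ and $\varepsilon\le1/2$, and let $x_F(\bar g)$ lie on the
central path. Some polygonal line with
${\cal O}(\sqrt{\nu/\beta}\,\ln(1/\varepsilon))$ segments $\beta$-follows the
path on $[\varepsilon\bar g,\bar g]$.
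\end{lem}

{\bf Proof:}
The function $\psi(g)=F(x_F(g))$ is convex and $\psi'(g)=-t(g)$. On an interval
$[g,2g]$ with $2g\le\bar g$ we have $0<t\le\nu/g$ by (S3). Put
$\omega=\beta/2-1$ and $M=\lceil\sqrt{\nu/\omega}\,\rceil$. Cut the interval
into at most $2M$ parts, each of length at most $g/M$, on which $t$ varies by
at most $\nu/(gM)$. On each part the chord of $\psi$ exceeds $\psi$ by at most
$\nu/M^2\le\omega$. By the convexity of $F$ and Lemma~\ref{Prox}, the segment
joining the two corresponding central points $\beta$-follows the path. We need
$\lceil\log_2(1/\varepsilon)\rceil$ such intervals.
\qed

We now describe inexact central points. Let $\Gamma\ge1$. A strictly feasible
point $x$ is {\it $\Gamma$-balanced} if there are $t\in\R$ and a nonzero vector
$w\ge0$ such that
\begin{equation}
  t\,c^T\Delta=\sum_{i=1}^n w_i\frac{\Delta_i}{x_i}
  \quad\forall\,\Delta\in\ker A,
  \qquad\quad
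  \max_i w_i\le\frac{\Gamma}{n}\sum_{i=1}^n w_i.
  \label{balanced}
\end{equation}
The first condition says that $A^Ty+s=tc$ and $x_is_i=w_i$ for some $(y,s)$.
Thus the feasibility equations hold exactly, and the complementarity products
may deviate from their average $\mu$ provided that none exceeds $\Gamma\mu$. A
path is $\Gamma$-balanced if all its points are. The logarithmic central path
is $1$-balanced. The symmetric neighbourhood \cite{CG} consists of the strictly
feasible primal-dual points with
\begin{equation}
  \gamma\mu\le x_is_i\le\mu/\gamma\quad\forall i,
  \label{NS}
\end{equation}
and their primal parts are $(1/\gamma)$-balanced.

Suppose that the feasible set is a polytope of dimension $d$. Parametrize it as
$P=\{z\in\R^d: x(z)\ge0\}$, where $x(z)=Bz+x^0$ and $B$ has rows $B_i^T$. Let
$X={\rm diag}(x(z))$. Up to positive constant factors, which do not change the
central path, the four barriers of the introduction are as follows.
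\begin{itemize}
\item The volumetric barrier is $\frac12\ln\det(B^TX^{-2}B)$.
\item The Lewis weight barrier is the maximum, over positive diagonal matrices
$D$, of $\frac12\ln\det(B^TX^{-1}DX^{-1}B)$ plus a term which depends only on
$D$ \cite{LS}.
\item The universal barrier is $\ln{\rm vol}\,(P-z)^\circ$, where $^\circ$
denotes the polar.
\item The entropic barrier is the convex conjugate of
$\theta\mapsto\ln\int_P\exp(\theta^Tz')\,dz'$.
\end{itemize}

\begin{lem}
\label{Weights}
For each of these barriers and each interior point $z$ we have
\[
  -\nabla F(z)=\sum_{i=1}^n w_i\frac{B_i}{x_i(z)},\qquad
  0\le w_i\le1,\qquad\sum_{i=1}^n w_i=d.
\]
Hence the points $x_F(g)$ are $(n/d)$-balanced. This remains true after a
positive multiple of the logarithmic barrier is added to $F$.
\end{lem}

{\bf Proof:}
For the first two barriers, differentiation with $D$ fixed at $I$ or at its
optimal value gives the formula. The $w_i$ are the diagonal entries of the
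orthogonal projection onto the range of $D^{1/2}X^{-1}B$, so they lie in
$[0,1]$ and sum to $d$.

For the universal barrier, triangulate the normal fan of $P$ into cones spanned
by $d$-tuples $\{-B_i:i\in J\}$. The polar of $P-z$ is the union of the
simplices with vertices $0$ and $-B_i/x_i(z)$, $i\in J$. Its volume is
therefore
\[
  \sum_J\frac{|\det B_J|}{d!\,\prod_{i\in J}x_i(z)}.
\]
Draw $J$ with probability proportional to its term in this sum. The formula
holds with $w_i=\Pr(i\in J)$.

For the entropic barrier, $\theta=\nabla F(z)$ is the vector for which a random
point $Z\in P$ with density $\rho(z')\propto\exp(\theta^Tz')$ has mean $z$.
Assign each facet to one inequality which defines it. Let $\rho_i$ be the
integral of $\rho/\|B_i\|$ over the facet assigned to $i$, and let $\rho_i=0$
if there is none. The divergence theorem, applied to $\rho$ and to
$(z'-z)\rho$, gives
\[
  \theta=-\sum_i\rho_iB_i,\qquad d=\sum_i\rho_i\,x_i(z).
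\]
Put $w_i=\rho_i\,x_i(z)$. If $\rho_i>0$, the function
$\tau\mapsto\Pr(x_i(Z)\ge\tau)$ is log-concave by Pr\'ekopa's theorem. At
$\tau=0$ it has value $1$ and right derivative $-\rho_i$, so it is at most
$\exp(-\rho_i\tau)$. Integrating gives $x_i(z)=\E\,x_i(Z)\le1/\rho_i$, that is,
$w_i\le1$.

Finally, the logarithmic barrier adds the same constant to every $w_i$, which
preserves the inequality in (\ref{balanced}).
\qed

\section{Worst-case lower bounds}
\label{Lower}

The first three theorems rest on one polygon. Fix an integer $k\ge1$ and
numbers $0<a_0<\dots<a_q$ with
\begin{equation}
  1/k\le\ln(a_{i+1}/a_i)\le2/k.
  \label{spacing}
\end{equation}
The tangents to the parabola $u=h^2$ at $h=a_i$ have the slacks
\begin{equation}
  \sigma_i(u,h)=u-2a_ih+a_i^2=(u-h^2)+(h-a_i)^2.
  \label{sigma}
\end{equation}
Let $\Pi$ be the set of $(u,h)\ge0$ with $\sigma_i(u,h)\ge0$ for all $i$. For
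$j=0,\dots,q-1$, the tangents $j$ and $j+1$ meet at the corner
\[
  u_j=a_ja_{j+1},\qquad h_j=(a_j+a_{j+1})/2,
\]
and we have
\begin{equation}
  \sigma_i(u_j,h)=(a_i-a_j)(a_i-a_{j+1})+2a_i(h_j-h).
  \label{corner}
\end{equation}
In particular $(u_j,h)\in\Pi$ exactly when $0\le h\le h_j$.

In each of our programs, the objective $u$ and a second linear function $h$ map
the feasible set into $\Pi$. Put
\[
  \eta=\frac{1}{40\beta k^2}.
\]
We say that a path {\it reaches corner $j$} if $h\ge(1-\eta)h_j$ at its point
$x(u_j)$. The corners lie outside the parabola, whereas feasibility forces a
trajectory back to the parabola between any two of them. This gives the
following count.

\begin{lem}
\label{Count}
Suppose that a path reaches $R$ corners. A trajectory of degree $p$ which
$\beta$-follows it on $[u_0,u_{q-1}]$ has at least $R/(p+1)$ arcs.
\end{lem}

{\bf Proof:}
Let corner $j$ be reached and put $\delta=a_{j+1}-a_j$. By (\ref{spacing}),
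$\delta\ge a_{j+1}/(2k)$. By (\ref{corner}), both $\sigma_j$ and $\sigma_{j+1}$
are at most $2\eta a_{j+1}^2$ at $x(u_j)$. By (\ref{affine}), the trajectory
contains a point at which
\[
  0\le\sigma_j,\ \sigma_{j+1}\le2\beta\eta\,a_{j+1}^2<\delta^2/4.
\]
Mark this point. As $\sigma_j-\sigma_{j+1}=2\delta(h-h_j)$, it satisfies
$a_j<h<a_{j+1}$. One of $|h-a_j|$ and $|h-a_{j+1}|$ is at least $\delta/2$, so
(\ref{sigma}) gives $u-h^2<0$ there.

Between two marked points $h$ takes one of the values $a_i$, and then
$u-h^2=\sigma_i\ge0$. On a single arc, $u-h^2$ is a polynomial of degree at
most $2p$. If the arc contains $R'\ge1$ marked points, this polynomial is
nonzero and has at least $2(R'-1)$ roots, counted with multiplicity. Hence
$R'\le p+1$.
\qed

To push the path into the corners we split $h$ into many variables:
\begin{equation}
  \min\ u\quad\mbox{s.t.}\quad
  \sigma_i=u-2a_ih+a_i^2\ \ (0\le i\le q),\qquad(u,\sigma,v)\ge0,
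  \label{base}
\end{equation}
where $h$ abbreviates $v_1+\dots+v_N$. We use two versions of (\ref{base}):
\begin{itemize}
\item LP1 has the additional equations $v_1=\dots=v_N$;
\item LP2 has an additional variable $\bar u\ge0$ and the equation
$u+\bar u=4a_q^2$.
\end{itemize}
In both, $N$ is chosen so that there are $n$ variables in all. The optimal
value is zero.

Let $\beta,\Gamma\ge1$ and $L=\ln(1/\varepsilon)$. In Sections \ref{SecOrthant}
and \ref{SecBalanced} we assume $n\ge700\beta\Gamma$ and
$0<L\le\sqrt{n/\Gamma}$, and we take
\[
  k=\Big\lfloor\sqrt{n/(700\beta\Gamma)}\Big\rfloor,\qquad
  q=\lceil kL/4\rceil,\qquad a_0=k,\qquad
  a_{i+1}=\lceil a_i\exp(1/k)\rceil.
\]
Then (\ref{spacing}) holds and the data are integers with ${\cal O}(L+\log n)$
bits each. Put $\bar g=u_{q-1}$. Since $\ln(u_{q-1}/u_0)\le4(q-1)/k\le L$, all
the levels $u_j$ lie in $[\varepsilon\bar g,\bar g]$. Moreover
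\begin{equation}
  q+3\le\frac{n}{8\Gamma},\qquad 87\beta k^2\le\frac{n}{8\Gamma},\qquad
  q\ge\frac{L}{212}\sqrt{\frac{n}{\beta\Gamma}}.
  \label{params}
\end{equation}

At a strictly feasible point consider the direction
\begin{equation}
  \Delta v=v,\qquad\Delta\sigma_i=-2a_ih,\qquad\Delta u=\Delta\bar u=0.
  \label{dir}
\end{equation}
It preserves the equations and the objective, and it increases $h$. The sum of
the relative decreases of the slacks along it is
\[
  \Phi(u,h)=\sum_{i=0}^q\frac{2a_ih}{\sigma_i(u,h)},
\]
which is an increasing function of $h$.

\begin{lem}
\label{Pressure}
For every $j$ we have $\Phi(u_j,(1-\eta)h_j)\le87\beta k^2$.
\end{lem}

{\bf Proof:}
By (\ref{corner}), the terms $i=j$ and $i=j+1$ are at most $1/\eta$ each. For
the others we use $h\le a_{j+1}$ and the inequality
$ab/(b-a)^2\le1/\ln^2(b/a)$ between the geometric and logarithmic means. For
$i=j+1+l$ with $l\ge1$, the term is at most
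\[
  \frac{2a_ia_{j+1}}{(a_i-a_{j+1})^2}\le\frac{2k^2}{l^2}.
\]
For $i=j-l$ with $l\ge1$, it is at most
\[
  \frac{2a_ia_{j+1}}{(a_j-a_i)(a_{j+1}-a_i)}
  \le\frac{2a_ia_j}{(a_j-a_i)^2}\le\frac{2k^2}{l^2}.
\]
The total is at most $2/\eta+4k^2\sum_{l\ge1}l^{-2}\le80\beta k^2+7k^2$.
\qed

\subsection{Analysis of an arbitrary barrier for the orthant}
\label{SecOrthant}

Let $F$ be any self-concordant barrier for $\R^n_+$. We assume nothing about
its parameter, and it need not be separable, symmetric or homogeneous. Take
$\Gamma=1$ in the parameters above.

Let $T$ be a permutation matrix times a positive diagonal matrix. The change of
variables $x\mapsto Tx$ turns (\ref{LP}) into another program in standard form,
and preserves objective values, degrees and relation (\ref{follow}). Using $F$
on the new program amounts to using $F_T(x)=F(Tx)$ on the old one. By (S4) all
partial derivatives of $F_T$ are negative, so the numbers
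\[
  \pi_i^T(x)=\frac{x_i\,\partial_iF_T(x)}{\sum_l x_l\,\partial_lF_T(x)}
\]
are positive and sum to one. At a given point they can be very uneven. On
average over $T$ they are not.

\begin{lem}
\label{Average}
For every finite set $Y$ of positive vectors there is a random $T$ such that
$\E\,\pi_i^T(y)\le2/n$ for all $y\in Y$ and all $i$.
\end{lem}

{\bf Proof:}
Let $T=QD$. Here $Q$ is the matrix of a uniformly random permutation $\kappa$,
and independently the numbers $\ln D_{ii}$ are independent and uniform on
$[0,H]$. Then $\pi_i^T(y)=\pi^I_{\kappa(i)}(QDy)$.

Let $\mathbf 1$ be the vector of ones. The entries of $D\mathbf 1$ are
independent and identically distributed, so $QD\mathbf 1$ is independent of
$\kappa$. Hence $\E\,\pi_i^T(\mathbf 1)=1/n$. The total variation distance
between the laws of $Dy$ and $D\mathbf 1$ is at most $\sum_l|\ln y_l|/H$. For
large $H$ this is at most $1/n$ for all $y\in Y$. Since $0\le\pi^T_i\le1$, the
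lemma follows.
\qed

The central points depend on $T$, so Lemma~\ref{Average} cannot be applied to
them. We apply it to fixed test points and locate the central points by
convexity.

\begin{lem}
\label{Half}
For some rational $T$, the central path of $F_T$ in LP1 reaches at least $q/2$
corners.
\end{lem}

{\bf Proof:}
Let $y^j$ be the feasible point of LP1 with $(u,h)=(u_j,(1-\eta)h_j)$, and apply
Lemma~\ref{Average} to these $q$ points. The derivative of $F_T$ at $y^j$ in the
direction (\ref{dir}) is a positive multiple of
\[
  \sum_{i=0}^q\pi^T_{\sigma_i}\frac{2a_ih}{\sigma_i}-\sum_{l=1}^N\pi^T_{v_l}
  =Z_j-1,\qquad\mbox{where}\quad
  Z_j=\pi^T_u+\sum_{i=0}^q\pi^T_{\sigma_i}\Big(1+\frac{2a_ih}{\sigma_i}\Big).
\]
Lemma~\ref{Pressure} and (\ref{params}) give
\[
  \E\,Z_j\le\frac2n\,(q+2+87\beta k^2)\le\frac12.
\]
By Markov's inequality, $Z_j<1$ with probability at least $1/2$. So for some
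$T$ we have $Z_j<1$ for at least $q/2$ indices $j$. These inequalities are
strict, hence $T$ may be taken rational.

The level set $u=u_j$ of LP1 is a segment parametrized by $h$. If $Z_j<1$, the
convex function $F_T$ is decreasing in $h$ at $y^j$. Its minimizer therefore
has $h>(1-\eta)h_j$. Finally, LP1 has a recession direction along which $u$
increases, so (S4) gives $t(g)>0$ at every level $g>0$. The minimizers thus
belong to the central path.
\qed

\begin{teo}
\label{ThmOrthant}
Let $\beta\ge1$, $n\ge700\beta$ and $0<\ln(1/\varepsilon)\le\sqrt n$. For every
self-concordant barrier $F$ for $\R^n_+$ there are a rational linear program
(\ref{LP}) and a level $\bar g$ on its central path with the following
property. Every trajectory of degree $p$ which $\beta$-follows the central path
of $F$ on $[\varepsilon\bar g,\bar g]$ has at least
\[
  \frac{1}{424(p+1)}\sqrt{\frac n\beta}\;\ln\frac1\varepsilon
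\]
arcs.
\end{teo}

{\bf Proof:}
Take LP1 in the variables $Tx$, with $T$ from Lemma~\ref{Half}, and apply
Lemma~\ref{Count} and (\ref{params}).
\qed

By Lemma~\ref{Upper}, the logarithmic barrier attains this order for
$\beta\ge3$ and $\varepsilon\le1/2$. In this range it is therefore optimal, up
to a constant factor, among all barriers for the orthant.

\subsection{Analysis of barriers which depend on the data}
\label{SecBalanced}

A barrier built from the feasible polytope may ignore the repeated constraint
in LP1. It cannot ignore the variables $v_l$ in LP2, because each of them
defines a different facet. In fact no inequality of LP2 is redundant: the point
$(u,h)=(a_i^2,a_i)$ with $v>0$ makes only $\sigma_i$ vanish, and the other
variables are checked in the same way. The dimension of LP2 is
$d=N+1\ge7n/8$.

For weights $w$ as in (\ref{balanced}), let $W_v$ be the total weight of
$v_1,\dots,v_N$, let $W_o$ be the total weight of the other variables, and let
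$\bar w=(W_v+W_o)/n$.

\begin{lem}
\label{AllCorners}
In LP1 and in LP2, every $\Gamma$-balanced path reaches all $q$ corners. In LP2,
every $\Gamma$-balanced point with $u\le a_q^2$ has $t>0$.
\end{lem}

{\bf Proof:}
By (\ref{params}), $W_o\le(q+3)\Gamma\bar w\le n\bar w/8$, and so
$W_v\ge7n\bar w/8$. Substituting the direction (\ref{dir}) into
(\ref{balanced}) gives
\[
  W_v=\sum_{i=0}^q w_{\sigma_i}\frac{2a_ih}{\sigma_i}
  \le\Gamma\bar w\,\Phi(u,h).
\]
Thus $\Phi(u,h)\ge7n/(8\Gamma)>87\beta k^2$. At the level $u=u_j$,
Lemma~\ref{Pressure} and the monotonicity of $\Phi$ give $h>(1-\eta)h_j$.

If $u\le a_q^2$, then $\sigma_q\ge0$ gives $h\le a_q$. By (\ref{sigma}), LP2 has
a feasible point $x'$ with $u'=4a_q^2$ and $v'=2v$. Taking $\Delta=x'-x$ in
(\ref{balanced}) gives $t(u'-u)\ge W_v-W_o>0$.
\qed

The second assertion shows that the central paths considered below start above
the level $\bar g$.

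\begin{teo}
\label{ThmBalanced}
Let $\beta,\Gamma\ge1$, $n\ge700\beta\Gamma$ and
$0<\ln(1/\varepsilon)\le\sqrt{n/\Gamma}$. In LP1 and in LP2, every trajectory of
degree $p$ which $\beta$-follows a $\Gamma$-balanced path on
$[\varepsilon\bar g,\bar g]$ has at least
\[
  \frac{1}{212(p+1)}\sqrt{\frac{n}{\beta\Gamma}}\;\ln\frac1\varepsilon
\]
arcs. In particular the bound holds:
\begin{itemize}
\item[(a)] with $\Gamma=2$, for the central paths of the logarithmic,
volumetric, Lewis weight, universal and entropic barriers of LP2;
\item[(b)] with $\beta=1$ and $\Gamma=1/\gamma$, for every trajectory which
takes the objective from $\bar g$ to $\varepsilon\bar g$ and whose points are
primal parts of points satisfying (\ref{NS}).
\end{itemize}
\end{teo}

{\bf Proof:}
Combine Lemmas \ref{Count} and \ref{AllCorners} with (\ref{params}). Part (a)
follows from Lemma~\ref{Weights}, since $n/d\le2$. In (b) the trajectory meets
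every level by continuity. Choosing one of its points on each level gives a
$(1/\gamma)$-balanced path which it $1$-follows.
\qed

Here $d$ and $n$ have the same order. The universal and entropic barriers have
$\nu={\cal O}(d)$ \cite{NN,BE}, so for $\beta\ge3$ and $\varepsilon\le1/2$ their
worst case is $\Theta(\sqrt{d/\beta}\,\log(1/\varepsilon))$ segments. The Lewis
weight barrier has $\nu={\cal O}(d\log^5n)$ \cite{LS}, and its worst case is
determined up to a polylogarithmic factor.

\subsection{Analysis of the high accuracy case}

So far each tangent has had its own variable, and this is what restricts $L$.
We now describe $2^r$ tangents with ${\cal O}(r)$ variables, adapting the
reflections of \cite{BN,KP} to the parabola. Assume that
\begin{equation}
  L\ge1,\qquad n\ge700\beta\Gamma\Lambda^2,\qquad\mbox{where}\quad
  \Lambda=4\lceil\log_2(nL)\rceil+3.
  \label{high}
\end{equation}
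For constant $\beta$ and $\Gamma$ this allows $L$ up to $2^{\Omega(\sqrt n)}$.
Let $k=\lfloor\sqrt{n/(700\beta\Gamma)}/\Lambda\rfloor$, and let $r$ be the
largest integer with $2^r-2\le kL/4$. Starting from $\lambda_0=1$ and
$S_0=\{1\}$, define
\[
  \lambda_i=\lceil k\lambda_{i-1}^2\exp(1/k)\rceil/k,\qquad
  S_i=S_{i-1}\cup\{\lambda_i/a:a\in S_{i-1}\}.
\]
Then $1/k\le\ln(\lambda_i/\lambda_{i-1}^2)\le2/k$. By induction, $\min S_i=1$,
$\max S_i=\lambda_i$, and consecutive elements of $S_i$ satisfy
(\ref{spacing}). Let $a_0,\dots,a_q$ be the elements of $S_r$, so that
$q=2^r-1>kL/8$. As before, all levels $u_j$ lie in $[\varepsilon\bar g,\bar g]$
with $\bar g=u_{q-1}$.

In LP1 and LP2, replace the variables $\sigma_i$ and their equations by the
system
\begin{equation}
\begin{array}{l}
  \xi_r=u,\qquad\zeta_r=1,\qquad\xi_0+\zeta_0\ge2h,\qquad
  \xi,\zeta\ge0,\\[3pt]
  \xi_{i-1}\le\xi_i,\qquad\xi_{i-1}\le\lambda_i\zeta_i,\qquad
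  \xi_{i-1}+\lambda_i\zeta_{i-1}=\xi_i+\lambda_i\zeta_i\qquad(1\le i\le r).
\end{array}
\label{lift}
\end{equation}
After substituting for $\xi_r,\zeta_r$ and adding slacks, there are
$M\le4r+3\le\Lambda$ variables other than $v$. We again choose $N$ so that the
total is $n$, and call the results the {\it lifted} programs. Their level sets
are bounded. Strictly feasible points exist on every level $0<u<4a_q^2$: take
the $\xi_i$ with $i<r$, and then $h$, positive and small enough.

\begin{lem}
\label{Lift}
For $(u,h)\ge0$, system (\ref{lift}) has a solution if and only if
$(u,h)\in\Pi$.
\end{lem}

{\bf Proof:}
Let $\varphi_i(\xi,\zeta)=\min_{a\in S_i}(\xi/a+a\zeta)$. Then $(u,h)\in\Pi$
means $2h\le\varphi_r(u,1)$. Fix $(\xi_i,\zeta_i)\ge0$ and consider the line
$\xi+\lambda_i\zeta=\xi_i+\lambda_i\zeta_i$. For $a\in S_{i-1}$ we have
$a^2<\lambda_i$, so $\xi/a+a\zeta$ increases with $\xi$ along this line. The
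line contains $(\xi_i,\zeta_i)$ and $(\lambda_i\zeta_i,\xi_i/\lambda_i)$. The
values at these two points are the terms of $\varphi_i(\xi_i,\zeta_i)$ for $a$
and for $\lambda_i/a$. Hence (\ref{lift}) implies
\[
  \varphi_{i-1}(\xi_{i-1},\zeta_{i-1})\le\varphi_i(\xi_i,\zeta_i),
\]
with equality for the admissible choice
$\xi_{i-1}=\min\{\xi_i,\lambda_i\zeta_i\}$. The largest possible value of
$\xi_0+\zeta_0=\varphi_0(\xi_0,\zeta_0)$ is therefore $\varphi_r(u,1)$.
\qed

\begin{lem}
\label{LiftCorners}
In the lifted programs, every $\Gamma$-balanced path reaches all $q$ corners.
For every self-concordant barrier $F$ for $\R^n_+$ there is a rational $T$ such
that the central path of $F_T$ in the lifted LP1 reaches at least $q/2$ corners.
\end{lem}

{\bf Proof:}
Let $x$ be a balanced point with $u=u_j$. By Lemma~\ref{Lift} there is a
feasible point $x^*$ with $(u^*,h^*)=(u_j,h_j)$ and $v^*=(h_j/h)v$. Taking
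$\Delta=x^*-x$ in (\ref{balanced}) gives $0\ge W_v(h_j/h-1)-W_o$. Since
$W_o\le M\Gamma\bar w\le n\bar w/2$, we obtain
\[
  1-h/h_j\le h_j/h-1\le W_o/W_v\le2\Gamma M/n\le\eta.
\]

For the second assertion, let $C_j$ be the compact set of feasible points with
$u=u_j$ and $h\ge(1-\eta)h_j$. Let $x^*\in C_j$ have $h=h_j$. For each of the
$M$ variables $x_i$ other than $v$, let $x^{(i)}$ maximize $x_i$ over $C_j$. The
test point
\[
  y^j=\frac12x^*+\frac1{2M}\sum_i x^{(i)}
\]
is strictly positive and has $h\ge(1-\eta/2)h_j$. For each of these $M$
variables, $x_i\le2My^j_i$ on $C_j$. Apply Lemma~\ref{Average} to the points
$y^j$, and let $Z_j$ be the sum of $\pi_i^T(y^j)$ over these variables.

Suppose that corner $j$ is not reached. The segment from $y^j$ to the central
point on its level contains a point $x\in C_j$ with $h=(1-\eta)h_j$. By
convexity $F_T(x)\le F_T(y^j)$, and so $\nabla F_T(y^j)^T(x-y^j)\le0$. As all
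the $v_l$ are equal in LP1, this yields
\[
  0\le\sum_{i=1}^n\pi_i^T(y^j)\Big(\frac{x_i}{y^j_i}-1\Big)
  \le-\frac\eta2(1-Z_j)+(2M-1)Z_j.
\]
Hence $Z_j\ge\eta/(4M)$. Since $\E\,Z_j\le2M/n$, this event has probability at
most $8M^2/(\eta n)=320\beta k^2M^2/n<1/2$. We conclude as in
Lemma~\ref{Half}.
\qed

\begin{teo}
\label{ThmHigh}
Under (\ref{high}), Theorem~\ref{ThmOrthant} (with $\Gamma=1$) and
Theorem~\ref{ThmBalanced} hold for the lifted programs, without their upper
limits on $\ln(1/\varepsilon)$ and with their bounds divided by $2\Lambda$.

In particular, for fixed $\beta$ and $p$ and all large $n$, there is a rational
linear program with $n$ variables and input length ${\cal L}$ with the following
property. For each barrier in Theorem~\ref{ThmBalanced}(a), a trajectory which
$\beta$-follows the central path from its start to a gap of at most $1$ has
$\Omega(\sqrt n\,{\cal L}/\log n)$ arcs.
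\end{teo}

{\bf Proof:}
We have $q>kL/8\ge L\sqrt{n/(\beta\Gamma)}/(424\Lambda)$, so the bounds follow
from Lemmas \ref{Count} and \ref{LiftCorners}. The lifted LP2 has dimension at
least $N\ge n/2$, so Lemma~\ref{Weights} applies with $\Gamma=2$. The proof that
$t>0$ in Lemma~\ref{AllCorners} carries over by Lemma~\ref{Lift}.

For the last assertion take the lifted LP2 with $\Gamma=2$ and $L=n^2$. Then
$\Lambda={\cal O}(\log n)$, and the program has ${\cal O}(\log n)$ equations.
Its entries have constant size, except for $4a_q^2=4\lambda_r^2$ and a bounded
number of copies of each $\lambda_i$. The number $\lambda_i$ has
${\cal O}(\log n+2^i/k)$ bits. Hence
${\cal L}={\cal O}(n\log n+2^r/k)={\cal O}(L)$. The path starts above the level
$u_{q-1}$, and $u_0>1$, so the trajectory must follow it through all the
corners.
\qed

\subsection{Analysis of a maximum flow problem}

Fix $\gamma\in(0,1)$ and an integer $k\ge1$, and put
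$\ell=\lceil18k/\gamma^2\rceil$. The network has a source $z_*$, a sink $z_0$,
and further nodes $z_1,\dots,z_k$. Its arcs, all of capacity one, are:
\begin{itemize}
\item one arc from $z_*$ to each $z_j$, $j\ge1$, whose flow we denote by $f_j$;
\item $\ell$ parallel arcs from $z_{j-1}$ to $z_j$ for each $j\ge1$;
\item $k$ parallel arcs from $z_k$ to $z_0$.
\end{itemize}
We maximize $\sum_jf_j$ subject to flow conservation at $z_1,\dots,z_k$. The
optimal value is $k$. The number of arcs is $m=k\ell+2k$, so
$k=\Theta(\gamma\sqrt m)$.

The dual variables are potentials $y$, with $y(z_*)=1$ and $y(z_0)=0$, and
slacks $s_e^+,s_e^->0$. For an arc $e$ from $z$ to $z'$ they satisfy
$s^+_e-s^-_e=y(z)-y(z')$. Condition (\ref{NS}) says that all the products
$f_es_e^-$ and $(1-f_e)s_e^+$ lie in $[\gamma\mu,\mu/\gamma]$. It forces the
source arcs to fill up one at a time.

\begin{lem}
\label{Order}
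Let (\ref{NS}) hold. If $i<j$, then $f_i\ge7/8$ or $f_j\le1/8$. If $\mu\ge1$,
then $f_j\le1/8$ for all $j$.
\end{lem}

{\bf Proof:}
By conservation, the total flow from $z_{j-1}$ to $z_j$ is at most that from
$z_k$ to $z_0$, and hence at most $k$. One of the $\ell$ parallel arcs
therefore has $f_e\le\gamma^2/18$. For this arc $s_e^-\ge18\mu/\gamma$ and
$s_e^+\le2\mu/\gamma$, so
\begin{equation}
  y(z_j)-y(z_{j-1})\ge16\mu/\gamma.
  \label{ladder}
\end{equation}
If $f_i<7/8$, the source arc to $z_i$ has $s^+<8\mu/\gamma$, and so
$y(z_i)>1-8\mu/\gamma$. Likewise $f_j>1/8$ implies $y(z_j)<1+8\mu/\gamma$. For
$i<j$ these two inequalities contradict (\ref{ladder}). If $\mu\ge1$, then
(\ref{ladder}) gives $y(z_j)\ge16\mu/\gamma>1+8\mu/\gamma$, and hence
$f_j\le1/8$.
\qed

\begin{teo}
\label{ThmFlow}
Consider a polygonal line of flows in this network, each point of which
satisfies (\ref{NS}) with some dual solution. Suppose that it starts with
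$\mu\ge1$ and ends at a flow of at least half the maximum value. Then it has at
least $3k/14-1/2$ segments, which is $\Omega(\gamma\sqrt m)$ for $k\ge3$.
\end{teo}

{\bf Proof:}
At the start all $f_j\le1/8$. At the end $\sum_jf_j\ge k/2$, so at least $3k/7$
indices have $f_j>1/8$. By Lemma~\ref{Order}, all but the largest of these have
$f_j\ge7/8$. For each such $j$ the line contains a point $P_j$ with $f_j=1/2$.

Suppose that one segment contains $P_i,P_j,P_l$ with $i<j<l$. By
Lemma~\ref{Order}, $f_j\le1/8$ at $P_i$ and $f_j\ge7/8$ at $P_l$. Hence
$P_j=(1-\alpha)P_i+\alpha P_l$ with $3/8\le\alpha\le1$. This gives
$f_l\ge\alpha/2>1/8$ at $P_j$, contrary to Lemma~\ref{Order}. Each segment thus
contains at most two of these points, and there are at least $3k/7-1$ of them.
\qed

\section{Practical scope of the lower bounds}
\label{Scope}

The theorems place no condition on search directions, step lengths or the
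accuracy of the linear algebra. They only require the whole of each step to
stay near the path.

For a barrier method, suppose that every point of a step is within $\omega$ of
minimizing $t\,c^Tx+F(x)$ for some $t$. By Lemma~\ref{Prox} and continuity, the
method $(2\omega+2)$-follows the path. This includes methods which keep the
Newton decrement below $1/2$. It also includes methods which raise $t$ so that
the excess is at most $\omega$ and then recentre by descent steps.

For primal-dual methods, Theorem~\ref{ThmBalanced}(b) applies to all steps
which remain in (\ref{NS}). The steps of the predictor-corrector method of
\cite{MTY} do so with $\gamma=1/2$. Its bound of
${\cal O}(\sqrt n\log(1/\varepsilon))$ iterations is therefore tight up to a
constant factor in the range of that theorem, which removes the loss $n^\delta$
in \cite{MT}.

Three cases are not covered. First, we make no claim about an arbitrary barrier
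designed after the whole instance is known. Theorem~\ref{ThmOrthant} fixes the
barrier before the program, and Theorem~\ref{ThmBalanced} requires a balanced
path. Second, the bounds do not apply to methods which move far from the path
or give a few constraints very large weights, as those of \cite{Madry,LiuS}
may. Third, no bound of this kind can hold in the one-sided neighbourhood
$x_is_i\ge\mu/2$. On the segment between the logarithmic primal-dual centres
with parameters $\mu_0$ and $\mu_0/2$, every product is at least $\mu_0/2$ by
the Cauchy--Schwarz inequality, while the average product is at most $\mu_0$.
In that neighbourhood one segment always suffices to halve the duality gap.

\section{Conclusions}
\label{Concl}

For $\log(1/\varepsilon)={\cal O}(\sqrt n)$, following a central path within a
factor $\beta$ takes $\Omega(\sqrt{n/\beta}\,\log(1/\varepsilon))$ steps in the
worst case. This holds for every barrier for the orthant and for the
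volumetric, Lewis weight, universal and entropic barriers of a polytope. The
bound is attained when $\nu={\cal O}(n)$, and it survives at much higher
accuracy with a logarithmic loss. For these barriers the square root is thus a
property of the paths themselves, which a sharper analysis or a better step
rule cannot remove. We do not know whether the logarithmic loss in
Theorem~\ref{ThmHigh} is necessary.

\end{document}
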